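\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\newcommand{\br}{\mathbf r}
\newcommand{\bc}{\mathbf c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
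\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Spectral universality of Sinkhorn-rescaled matrices]{Spectral Universality of Sinkhorn-rescaled Random Matrices\\ and of the Birkhoff Polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Random matrices, Sinkhorn algorithm, Birkhoff polytope, universality, Tracy--Widom law, circular law}
\subjclass[2020]{60B20, 15B51, 60F05}

\begin{abstract}
We study Sinkhorn-rescaled random matrices and uniformly distributed doubly stochastic matrices on the scale of individual eigenvalues. For a dense matrix with independent entries, the randomness of the Schr\"odinger potentials perturbs the normalized fluctuation matrix by about $n^{-1/2}$ in norm. We show that it moves singular values by only $n^{-1+\eps}$, and deduce optimal rigidity and Tracy--Widom fluctuations. For the doubly stochastic rescaling of an i.i.d.\ matrix we also prove the local circular law, the sharp spectral gap, and Ginibre statistics at every non-real point of the bulk.

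We then show that the Sinkhorn rescaling of an i.i.d.\ exponential matrix is within $n^{-1/2+\eps}$ of the uniform distribution on the Birkhoff polytope in total variation. Consequently, a uniform doubly stochastic matrix has Ginibre local statistics, its second singular value obeys the Tracy--Widom law, and its second eigenvalue has modulus $n^{-1/2}+O(n^{-1+\eps})$. The main tool is a stability theorem, in the sense of quadratic forms, for a random matrix perturbed by its own row and column sums.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Sinkhorn-rescaled random matrices}
Let $X$ be a nonnegative $m\times n$ matrix and let $(\br,\bc)$ be prescribed row and column sums. Sinkhorn's algorithm \cite{Sin64} normalizes the rows and the columns of $X$ in turn. When $X$ is scalable, it converges to the unique matrix of the form
\[
X^{\br,\bc}=D(e^{\alpha_X})\,X\,D(e^{\beta_X})
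\]
with margin $(\br,\bc)$. Here $D(\cdot)$ is the diagonal matrix with the given diagonal, and $\alpha_X,\beta_X$ are the \emph{Schr\"odinger potentials}.

Suppose that $X$ has independent entries and mean $\Lambda$, and let $(\alpha,\beta)$ be the potentials of $\Lambda$. Duan, Lyu and Powell \cite{DLP26} compared $X^{\br,\bc}$ with $\hat X^{\br,\bc}=D(e^\alpha)XD(e^\beta)$, whose entries are independent. When $m\asymp n$ and the entries are of order one, they showed that the two sets of potentials differ by $n^{-1/2+o(1)}$. Weyl's inequality then locates the normalized singular values with the same accuracy.

The potentials do fluctuate on the scale $n^{-1/2}$, so this argument cannot be pushed further. But consecutive singular values are $n^{-1}$ apart in the bulk and $n^{-2/3}$ apart at the edge. Moreover, a norm estimate gives no control on the eigenvalues of a non-normal matrix. This leaves the following question.
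\begin{description}
\item[Q1] Does a Sinkhorn-rescaled random matrix have the same local spectral behavior as a matrix with independent entries?
\end{description}

\subsection*{Rescaling and conditioning}
One can also impose a margin by conditioning. An i.i.d.\ exponential matrix conditioned to be doubly stochastic is uniformly distributed on the Birkhoff polytope $\mathcal B_n$. This is the canonical random Markov kernel with uniform stationary law. Its singular values obey the quarter-circle law \cite{CDS10} and its eigenvalues obey the circular law \cite{Ngu14}. Both statements concern positive fractions of the spectrum, so neither determines the spectral gap.
\begin{description}
\item[Q2] What are the spectral gap and the local spectral statistics of a uniform doubly stochastic matrix?
\item[Q3] How far is the law of a rescaled matrix from that of a conditioned one?
\end{description}
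For exponential entries we show that the distance in \textbf{Q3} tends to zero in total variation. Our results on \textbf{Q1} therefore apply to \textbf{Q2}.

\subsection*{Stability in the sense of quadratic forms}
Let $H$ be the Hermitization of the noise, and let $\cD$ be the diagonal matrix of random corrections to the scaling factors. The matrix $\cD H\cD-E$ is congruent to $H-E+\Delta$, where $\Delta=E(I-\cD^{-2})$. To leading order, $\Delta$ consists of the row sums of $H$ multiplied by $n^{-1/2}$. Its entries have random signs and the eigenvectors of $H$ are delocalized, which suggests that $\Delta$ is much smaller as a quadratic form than in norm. The difficulty is that $\Delta$ is a function of $H$. We prove that nevertheless
\begin{equation}\label{eq:form}
-\tfrac12\big(|H-E|+\eta\big)\le\Delta\le\tfrac12\big(|H-E|+\eta\big)
\end{equation}
with $\eta=n^{-1+\eps}$. This inequality takes the place of Weyl's inequality throughout the paper.

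\subsection{Organization}
Section \ref{sec:results} states the results and Section \ref{sec:related} discusses earlier work. The stability theorem is proved in Section \ref{sec:stability}. Section \ref{sec:proofs} treats, in this order, the potentials, the singular values, the eigenvalues, and the Birkhoff polytope.

\section{Statement of results}\label{sec:results}

\subsection{Overview of results}
There are four groups of results.

\smallskip\noindent\emph{Spectral stability.} Theorem \ref{thm:stability} gives \eqref{eq:form} for matrices with arbitrary mean and variance profile, assuming only that the resolvent is bounded.

\smallskip\noindent\emph{Singular values.} For inhomogeneous margins and means, Theorem \ref{thm:sticking} gives optimal rigidity and Theorem \ref{thm:TW} gives the Tracy--Widom law.

\smallskip\noindent\emph{Eigenvalues.} For doubly stochastic rescalings of i.i.d.\ matrices, Theorem \ref{thm:DS} gives the spectral gap, the local circular law and bulk universality.

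\smallskip\noindent\emph{The Birkhoff polytope.} Theorem \ref{thm:TV} compares rescaling with conditioning, and Corollary \ref{cor:Birkhoff} draws the spectral consequences.

\smallskip
We use the following notation. An event holds \emph{with very high probability} (w.v.h.p.) if it fails with probability $O(n^{-K})$ for every $K$. We write $a\prec b$ or $a=O_\prec(b)$ if $|a|\le n^\eps b$ w.v.h.p.\ for every $\eps>0$, uniformly in all deterministic parameters. For a matrix $M$, $\|M\|$ is the operator norm, $|M|_1=\sum|M_{ab}|$ and $|M|_\infty=\max|M_{ab}|$. Its singular values are $s_1(M)\ge s_2(M)\ge\cdots$, and
\[
|M|=(M^*M)^{1/2},\qquad \cH(M)=\begin{pmatrix}0&M\\M^*&0\end{pmatrix}.
\]
Eigenvalues $\lambda_k$ of Hermitian matrices are in decreasing order. Throughout, $\delta n\le m\le n$ for a fixed $\delta>0$.

\subsection{Spectral stability under self-normalization}

\begin{definition}[Noise matrix]
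A \emph{noise matrix} is a real $m\times n$ matrix $W$ with independent centered entries such that $\E|\sqrt n\,W_{ij}|^q\le C_q$ for all $q$. We set
\[
\xi=\xi(W)=n^{-1/2}\,\cH(W)\one\in\R^{m+n},\qquad \Xi=D(\xi).
\]
\end{definition}

\begin{definition}[Regularity and admissibility]
A random Hermitian matrix $H$ with resolvent $G(w)=(H-w)^{-1}$ is \emph{regular at} $E\in\R$ if $\la x,|G(E+\ii/n)|x\ra\prec1$ for deterministic unit vectors $x$. A random matrix $\Delta$ is \emph{admissible} for $W$ if
\[
\Delta=\sum_l C_l\,\Xi\,C_l'+\Delta'+\Delta'',\qquad \|\Delta'\|\prec n^{-1},\quad|\Delta''|_1\prec n^{-1/2},
\]
where the sum has boundedly many terms and $C_l,C_l'$ are deterministic with bounded norms.
\end{definition}

\begin{theorem}[Spectral stability]\label{thm:stability}
Let $H=H_0+\cH(W)$, where $W$ is a noise matrix and $H_0$ is any deterministic Hermitian matrix. Suppose that $H$ is regular at $E$ and that $\Delta$ is admissible for $W$. For $\eta\in[n^{-1},1]$ put $G=G(E+\ii\eta)$ and $K=|G|^{1/2}\Delta|G|^{1/2}$. Then
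\[
\|K\|\prec(n\eta)^{-1/12},\qquad \|K\|_{\rm HS}+|\tr G\Delta|\prec1 .
\]
\end{theorem}

Multiplying norms would give $\|K\|\prec n^{-1/2}\eta^{-1}$, which is small only when $\eta\gg n^{-1/2}$. The theorem makes $K$ small down to the eigenvalue spacing. The value $1/12$ plays no role below.

\subsection{Singular values of Sinkhorn-rescaled random matrices}

\begin{assumption}[Dense model]\label{ass:dense}
The margin satisfies $\br(i)/n,\ \bc(j)/m\in[\delta,\delta^{-1}]$ and $\|\br\|_1=\|\bc\|_1=mn$. The entries of $X$ are independent and nonnegative, with $\Lambda_{ij}=\E X_{ij}\ge\delta$, $\Var X_{ij}\ge\delta$ and $\E X_{ij}^q\le C_q$ for all $q$.
\end{assumption}

The total mass $mn$ is only a normalization. We will see that $X$ is scalable w.v.h.p. Up to a deterministic factor of order one, the two fluctuation matrices of \cite{DLP26} are
\begin{equation}\label{eq:AW}
A=n^{-1/2}D(e^{\alpha_X})(X-\Lambda)D(e^{\beta_X}),\qquad W=n^{-1/2}D(e^{\alpha})(X-\Lambda)D(e^{\beta}).
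\end{equation}
Since $e^{\alpha(i)+\beta(j)}\asymp1$ by \cite[Lem.~5.5]{DLP26}, $W$ is a noise matrix with variances of order $1/n$. Let $S_{ab}=\E\,\cH(W)_{ab}^2$, and let $\fm(w)$ solve the Dyson equation
\begin{equation}\label{eq:dyson}
-1/\fm_a(w)=w+(S\fm(w))_a,\qquad \im\fm_a(w)>0\ \text{ for }\im w>0.
\end{equation}
Define the probability measure $\nu$ on $[0,\infty)$ by $m^{-1}\sum_{i\le m}\fm_i(w)=\int w(\tau-w^2)^{-1}\nu(d\tau)$. Let $\rho$ be its density on $(0,\infty)$ and $\lambda_+$ the right endpoint of its support.

Fix $\eps_*>0$. We call $J\subset[2\eps_*,\eps_*^{-1}]$ a \emph{bulk interval} if $\rho\ge\eps_*$ on its $\eps_*$-neighborhood. At the edges we use the usual smoothness condition on the profile.
\begin{description}
\item[(H)] The rows, and the columns, can be split into boundedly many intervals of length $\asymp n$ such that on each resulting block $n\Var W_{ij}$ is a uniformly $\frac12$-H\"older function of $(i/n,j/n)$.
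\end{description}

\begin{theorem}[Sticking, rigidity and delocalization]\label{thm:sticking}
Suppose Assumption \ref{ass:dense} holds. Let $J$ be a bulk interval or, under \textup{(H)}, any interval in $[2\eps_*,\eps_*^{-1}]$. For every $\eps>0$ the following hold w.v.h.p.
\begin{description}
\item[(i)] $|\lambda_k(AA^T)-\lambda_k(WW^T)|\le n^{-1+\eps}$ for all $k$ with $\lambda_k(WW^T)\in J$.
\item[(ii)] If $J$ is a bulk interval, then $|\lambda_{k(\tau)}(AA^T)-\tau|\le n^{-1+\eps}$ for all $\tau\in J$, where $k(\tau)=\lceil m\,\nu([\tau,\infty))\rceil$.
\item[(iii)] Every unit singular vector $\psi$ of $A$ with squared singular value in $J$ satisfies $\|\psi\|_\infty\le n^{-1/2+\eps}$.
\end{description}
\end{theorem}

In the present regime, the bulk rigidity bound of \cite[Thm.~2.17]{DLP26} contains an additional term $\eps_{\rm cov}=n^{-1/2+o(1)}$. Part (ii) removes it. Part (i) also resolves the edge scale.

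\begin{theorem}[Tracy--Widom law]\label{thm:TW}
Suppose Assumption \ref{ass:dense} and \textup{(H)} hold, and the standardized entries of $X$ have a common law that does not depend on $n$. Define $\varpi$ by $\rho(\lambda_+-x)\sim\pi^{-1}\varpi\sqrt x$ as $x\downarrow0$. Then
\[
(\varpi m)^{2/3}\big(\lambda_1(AA^T)-\lambda_+\big)\xrightarrow{d}\mathrm{TW}_1 .
\]
If in addition $\Lambda$ has fixed rank $k$ and $s_k(\Lambda)/\sqrt n\to\infty$, the same holds with $n^{-1}s_{k+1}(X^{\br,\bc})^2$ in place of $\lambda_1(AA^T)$.
\end{theorem}

\subsection{Eigenvalues of doubly stochastic rescalings}
Now let $X$ be $n\times n$ with i.i.d.\ entries drawn from a fixed nonconstant law on $[0,\infty)$ with all moments finite. The law may be discrete and may charge $0$. Put $\theta=\E X_{11}/\sqrt{\Var X_{11}}$. Let $Y$ be the doubly stochastic rescaling of $X$, and let $\zeta_2,\dots,\zeta_n$ be the eigenvalues of $\theta\sqrt n\,Y$ on the invariant subspace $\one^\perp$.

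\begin{theorem}[Universality for doubly stochastic rescalings]\label{thm:DS}
Fix $\eps\in(0,1/2)$.
\begin{description}
\item[(i) Second singular value] $2^{-4/3}n^{2/3}\big(\theta^2n\,s_2(Y)^2-4\big)\xrightarrow{d}\mathrm{TW}_1$.
\item[(ii) Spectral gap] W.v.h.p.\ $\max_k|\zeta_k|\le1+n^{-1/2+\eps}$. With probability tending to one, $\max_k|\zeta_k|\ge1-n^{-1/2+\eps}$.
\item[(iii) Local circular law] Let $f\in C_c^\infty(\C)$, let $z_0=z_0(n)$ be bounded, and let $r=r(n)\in[n^{-1/2+\eps},1]$. Then, in probability,
\[
\frac1{nr^2}\sum_k f\Big(\frac{\zeta_k-z_0}r\Big)-\frac1{\pi r^2}\int_{|z|\le1}f\Big(\frac{z-z_0}r\Big)\,d^2z\longrightarrow0 .
\]
\item[(iv) Bulk universality] For fixed $z_0\notin\R$ with $|z_0|<1$, the point process $\{\sqrt n(\zeta_k-z_0)\}$ converges in distribution to the Ginibre process, that is, the determinantal process on $\C$ with kernel $\pi^{-1}e^{z\bar w-|z|^2/2-|w|^2/2}$.
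\end{description}
\end{theorem}

\subsection{The uniform distribution on the Birkhoff polytope}

\begin{theorem}[Equivalence of rescaling and conditioning]\label{thm:TV}
Let $Y$ be the doubly stochastic rescaling of an $n\times n$ matrix with i.i.d.\ exponential entries. For every $\eps>0$,
\[
d_{\rm TV}\big(\mathrm{Law}(Y),\,\mathrm{Unif}(\mathcal B_n)\big)=O(n^{-1/2+\eps}).
\]
\end{theorem}

The exponential law has $\theta=1$, so Theorems \ref{thm:DS} and \ref{thm:TV} give the following at once.

\begin{corollary}[Universality for the Birkhoff polytope]\label{cor:Birkhoff}
Let $Y$ be uniformly distributed on $\mathcal B_n$. Then parts \textup{(i)}, \textup{(iii)} and \textup{(iv)} of Theorem \ref{thm:DS} hold with $\theta=1$. With probability tending to one, the second largest modulus of an eigenvalue of $Y$ is $n^{-1/2}+O(n^{-1+\eps})$.
\end{corollary}

\begin{remark}[Scope]
We do not identify the eigenvalue process at real $z_0$ or on the unit circle, nor the bulk process of the singular values. Theorem \ref{thm:TV} is proved only for constant margins.
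\end{remark}

\section{Background and related work}\label{sec:related}

\subsection{Scaling of random matrices and biwhitening}
Landa \cite{Lan22} proved concentration of the scaling factors of positive random matrices. Landa, Zhang and Kluger \cite{LZK22} used data-dependent scalings to restore the Marchenko--Pastur law and its upper edge for count data. Our model and the matrices \eqref{eq:AW} come from \cite{DLP26}, and Lemma \ref{lem:fixed} adapts the fixed-point argument in the proof of \cite[Thm.~2.5]{DLP26}. These works control the random scaling in norm. Theorem \ref{thm:stability} uses cancellation among the scaling factors instead.

\subsection{Random stochastic matrices and matrices with given margins}
For matrices normalized by their row sums only, the circular law is due to Bordenave, Caputo and Chafa\"i \cite{BCC12}, following \cite{Cha10}. They bound the second eigenvalue by the second singular value, which gives twice the radius of the limiting disc.

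For the Birkhoff polytope, Chatterjee, Diaconis and Sly \cite{CDS10} transfer events from i.i.d.\ exponential matrices at the cost of a factor $n^{4n}$ in probability. Nguyen \cite{Ngu14} builds on their approach, and Lyu and Mukherjee \cite{LM24} develop a transference principle for general margins. A factor of this size allows only events of extremely small probability to be transferred, and so excludes local statistics. In total variation, \cite{CDS10} approximates submatrices of side $O(\sqrt n/\log n)$. Theorem \ref{thm:TV} concerns the whole matrix.

The closest precedent for Theorem \ref{thm:TV} is the work of Cappellini, Sommers, Bruzda and \.Zyczkowski \cite{CSBZ09}. They computed the density that Sinkhorn's algorithm induces on $\mathcal B_n$ from Dirichlet inputs, and chose the parameter so that it is flat near the center. Our change of variables is essentially theirs. We evaluate the resulting likelihood ratio at a typical point, using the volume formula of Canfield and McKay \cite{CM09}.

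\subsection{Local laws and universality}
Local results are known for some other self-normalized models, including sample correlation matrices \cite{BPZ12,PY12} and graph Laplacians \cite{HL20}. In those models the normalization is an explicit function of one row. Eigenvalue sticking under finite-rank perturbations is proved in \cite{KY13}, and non-centered adjacency matrices of random digraphs are treated in \cite{He23}.

We use known results for matrices with independent entries as inputs, and state them in Propositions \ref{prop:gram}, \ref{prop:circ} and \ref{prop:osman}. The cumulant method goes back to \cite{KKP96}. Summing an index into an isotropic resolvent entry is an idea we take from \cite{HKR18}, and expressing $|G|$ through $\im G$ is taken from \cite{CES22}.

Bulk universality for i.i.d.\ non-Hermitian matrices was proved in \cite{MO23,Osm24,DuY24}, after the four moment theorem of Tao and Vu \cite{TV15}. We follow the same three-step scheme. Each step needs a new argument here, because every entry of the rescaled matrix depends on all entries of $X$, and because rescaling destroys the independence of a Gaussian component.

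\section{Proof of spectral stability}\label{sec:stability}

\subsection{Preliminaries}
We use two standard facts about a noise matrix. There is a constant $C_0$ with $\|W\|\le C_0$ w.v.h.p., and for coefficients $c_{ij}$ independent of the entries that they multiply,
\begin{equation}\label{eq:linear}
\sum c_{ij}W_{ij}\prec n^{-1/2}\Big(\sum|c_{ij}|^2\Big)^{1/2}.
\end{equation}
In particular $\|\xi\|_\infty\prec n^{-1/2}$.

For any Hermitian matrix and $0<\eta\le\eta'\le1$, functional calculus gives
\begin{gather}
|G(E+\ii\eta')|\le|G(E+\ii\eta)|\le\frac{\eta'}\eta|G(E+\ii\eta')|,\label{eq:mono}\\
|G(E+\ii\eta)|\le4R,\qquad R:=I+\sum_{j\ge0:\ 2^j\eta\le1}\im G(E+\ii2^j\eta),\label{eq:dyadic}\\
|\la x,Gy\ra|^2\le\la x,|G|x\ra\la y,|G|y\ra,\qquad \|Gx\|^2=\eta^{-1}\la x,(\im G)x\ra,\label{eq:ward}
\end{gather}
where $G=G(E+\ii\eta)$ in the last line. Hence $H$ is regular at $E$ if and only if, for every $\eps>0$, we have $\la x,G(E+\ii\eta)y\ra\prec1$ for $\eta\in[n^{-1+\eps},1]$ and deterministic unit vectors $x,y$. In that case
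\begin{equation}\label{eq:below}
\la x,G(E+\ii\eta)y\ra\prec1\vee(n\eta)^{-1}\qquad\text{for all }\eta>0.
\end{equation}

\subsection{A moment bound}

\begin{lemma}\label{lem:moment}
Let $H$, $E$ and $\eta$ be as in Theorem \ref{thm:stability}, and put $\Psi=(n\eta)^{-1/2}$. Fix $k\ge h\ge1$. Let $\mathcal T$ be a product of $h$ traces of the form $\tr(\Xi R_1\Xi R_2\cdots\Xi R_j)$, with $k$ factors $\Xi$ in total. Suppose that each $R_l$ is either $C$ or $CG(E\pm\ii\eta_l)C'$, where $\eta_l\in[\eta,1]$ and $C,C'$ are deterministic with bounded norms. Then
\[
|\E\,\mathcal T|\prec\Psi^{(k/2-h)_+/3}.
\]
\end{lemma}

\begin{proof}
Put $V=\cH(W)$, and let $l^+$ be the cyclic successor of $l\in[k]$ in its trace. Then
\[
\mathcal T=n^{-k/2}\sum_{a_1,b_1,\dots,a_k,b_k}V_{a_1b_1}\cdots V_{a_kb_k}\,F,\qquad F=\prod_{l}(R_l)_{a_la_{l^+}} .
\]
For an unordered pair $p=\{a,b\}$, let $\partial_p$ be the derivative in $V_p=V_{ab}=V_{ba}$, and let $\kappa_q(p)=O(n^{-q/2})$ be the $q$th cumulant of $V_p$. Note that $\kappa_1=0$.

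\smallskip\noindent\textbf{Step 1: Cumulant expansion.} Put $p_l=\{a_l,b_l\}$. For fixed $L$ we claim that
\begin{equation}\label{eq:cumulant}
\E\Big[F\prod_lV_{p_l}\Big]=\sum_{\mathfrak B}\ \sum_{\sum r_B<L}\ \prod_{B\in\mathfrak B}\frac{\kappa_{|B|+r_B}(p_B)}{r_B!}\ \E\Big[\prod_{B\in\mathfrak B}\partial_{p_B}^{r_B}F\Big]+O_\prec(n^{-L/2}).
\end{equation}
Here $r_B\ge0$, and $\mathfrak B$ runs over the partitions of $[k]$ such that $p_l$ has a common value $p_B$ on each block $B$. Different blocks may carry the same pair.

If $F$ is a polynomial of degree less than $L$ in $V_{p_1},\dots,V_{p_k}$, then \eqref{eq:cumulant} is exact. Indeed, apply $\partial_{s_{p_1}}\cdots\partial_{s_{p_k}}$ to the formal series $\E e^{\sum s_pV_p}=\exp\sum_{p,q}\kappa_q(p)s_p^q/q!$ and compare coefficients. In general, subtract from $F$ its Taylor polynomial of degree $L-1$ at $V_{p_1}=\dots=V_{p_k}=0$. Since $V_p\prec n^{-1/2}$, the resolvent identity shows that \eqref{eq:below} holds uniformly while these entries are moved to zero. So the derivatives of order $r<L$ of the Taylor remainder are $O_\prec(n^{-(L-r)/2})$. The bound $\|G\|\le n$ lets us take expectations, and \eqref{eq:cumulant} follows. We choose $L$ so large that the error is negligible after summation over all indices.

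Fix $\mathfrak B$, with $q$ blocks, and fix $(r_B)$. We may assume $|B|+r_B\ge2$ for all $B$. Let $(i_B,j_B)=(a_l,b_l)$ for the first $l\in B$. For the other $l\in B$, fix whether $a_l=i_B$ or $a_l=j_B$. The indices $i_B,j_B$ are now summed without restriction.

Expand the derivatives using $\partial_{\{i,j\}}G=-G(e_ie_j^T+e_je_i^T)G$. This gives boundedly many monomials. Their factors have the form $\la Ce_a,GC'e_b\ra$ or $\la e_a,Ce_b\ra$, where $a,b$ are among the indices $i_B,j_B$. Regard such a factor as an edge between the blocks to which $a$ and $b$ belong. Before differentiation, the edges form $h$ closed walks that together visit every block. A derivative $\partial_{p_B}$ replaces one edge by a path of two edges through $B$. So this property holds for every monomial.

\smallskip\noindent\textbf{Step 2: Power counting.} The block $B$ carries the weight
\[
n^{-|B|/2}\kappa_{|B|+r_B}(p_B)=O(n^{-|B|-r_B/2}).
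\]
Unless $|B|=r_B=1$, this is $O(n^{-2}n^{-(|B|-2)_+})$, and the factor $n^{-2}$ turns the sum over $i_B,j_B$ into an average.

If $|B|=r_B=1$, the index $j_B$ occurs exactly once in the monomial, through the vector $e_{j_B}$. We sum it out before taking absolute values:
\[
\sum_jn^{-1/2}\kappa_2(\{i_B,j\})\,e_j=n^{-1}x_{i_B},
\]
where $x_{i_B}$ is deterministic and has bounded norm. The factor $n^{-1}$ turns the sum over $i_B$ into an average.

We have $\sum_B(|B|-2)_+\ge(k-2q)_+$. Hence the monomial contributes at most $O(n^{-(k-2q)_+})$ times the average, over the remaining indices, of the product of the absolute values of its edges. By \eqref{eq:below}, every edge is $O_\prec(1)$.

\smallskip\noindent\textbf{Step 3: Gain from edges between blocks.} If a block has no edge to another block, then one of the closed walks stays in it. So at least $(q-h)_+$ blocks have an edge to another block. Each such block $B$ has at least two such edges, because the walks are closed. At most one of them is attached to $B$ through a vector $x_{i_B}$. Choose one that is not, and let $f(B)\ne B$ be the block at its other end.

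Every subgraph of the graph with edges $\{B,f(B)\}$ has at most as many edges as vertices, so this graph is $3$-colorable. Hence there is a set $\mathcal I$ of at least $(q-h)_+/3$ of these blocks with $f(\mathcal I)\cap\mathcal I=\emptyset$. Keep the chosen edges of the blocks in $\mathcal I$ and bound all other edges by $O_\prec(1)$. Once the indices of the blocks outside $\mathcal I$ are fixed, the average factorizes over $B\in\mathcal I$. For a deterministic bounded vector $y$, Cauchy--Schwarz and \eqref{eq:ward} give
\[
\frac1n\sum_a|\la Ce_a,Gy\ra|\lesssim n^{-1/2}\|Gy\|\prec\Psi .
\]
For an edge without a resolvent the bound is $n^{-1/2}\le\Psi$. Thus the monomial contributes
\[
O_\prec\big(n^{-(k-2q)_+}\Psi^{(q-h)_+/3}\big)=O_\prec\big(\Psi^{(k/2-h)_+/3}\big),
\]
where we used $n^{-1}\le\Psi\le1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:stability}}]
It suffices to treat each summand of $\Delta$. Note that $\|K\|_{\rm HS}$ and $|\tr G\Delta|$ are at most the trace norm of $K$. For $\Delta'$ we have $\|K\|\prec(n\eta)^{-1}$, and the trace norm is at most $\|\Delta'\|\tr|G|\prec1$. For $\Delta''$ the trace norm is at most $|\Delta''|_1\max_a|G|_{aa}\prec n^{-1/2}$.

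Now let $\Delta=C\Xi C'$. By \eqref{eq:dyadic}, for every fixed $q$,
\[
\|K\|^{2q}\le\tr(KK^*)^q\le16^q\tr(R\Delta R\Delta^*)^q .
\]
The right side is a combination of $O(\log^{2q}n)$ traces as in Lemma \ref{lem:moment}, with $k=2q$ and $h=1$. So $\E\|K\|^{2q}\prec\Psi^{(q-1)/3}$. Markov's inequality with large $q$ gives $\|K\|\prec\Psi^{1/6}$. In the same way, $\|K\|_{\rm HS}^{2q}$ and $|\tr G\Delta|^{2q}$ are controlled by products of traces, and Lemma \ref{lem:moment} shows that their expectations are $O_\prec(1)$.
\end{proof}

\begin{corollary}\label{cor:stab}
In the setting of Theorem \ref{thm:stability}, fix $\eps>0$ and let $w=E+\ii\eta$ with $\eta\in[n^{-1+\eps},1]$. Then the following hold.
\begin{description}
\item[(a)] $\la x,(H+\Delta-w)^{-1}y\ra\prec1$ for deterministic unit vectors $x,y$.
\item[(b)] $\log|\det(H+\Delta-w)|-\log|\det(H-w)|\prec1$.
\item[(c)] If $\Delta$ is Hermitian, then $H+\Delta$ is regular at $E$, and \eqref{eq:form} holds w.v.h.p.
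\end{description}
\end{corollary}

\begin{proof}
W.v.h.p.\ $\|K\|\le1/2$. We have $H+\Delta-w=|G|^{-1/2}(O+K)|G|^{-1/2}$, where $O=(H-w)|G|$ is unitary. This gives (a). The difference in (b) equals $\log|\det(I+O^*K)|$, which is at most $|\tr G\Delta|+\|K\|_{\rm HS}^2$ in absolute value. For (c), use (a) and $\pm\Delta\le\frac12|G|^{-1}\le\frac12(|H-E|+\eta)$.
\end{proof}

\section{Proofs for Sinkhorn-rescaled random matrices}\label{sec:proofs}

\subsection{The Schr\"odinger potentials}
We will need to rescale matrices with a Gaussian component, so we do not assume nonnegativity here. Let $\Lambda_0$ be deterministic with entries of order one, and let $d=\cH(\Lambda_0)\one$ be its margin. For real $W$ and $y\in\R^{m+n}$ put
\[
X_W[y]=\big(e^{y_i+y_{m+j}}(\Lambda_0+\sqrt n\,W)_{ij}\big)_{ij},\qquad F_W(y)=n^{-1}\big(\cH(X_W[y])\one-d\big).
\]
Let $\one_\pm=(\one_m,-\one_n)$. Then $F_W$ takes values in $\one_\pm^\perp$, it is invariant under translation along $\one_\pm$, and $F_W(0)=\xi(W)$.

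\begin{lemma}\label{lem:fixed}
There are constants $c_0,c_1>0$ such that the following holds for large $n$. For every $W$ in
\[
\Omega=\{W:\|W\|<2C_0,\ \|\xi(W)\|_\infty<c_0\},
\]
the map $F_W$ has a unique zero $x(W)$ in $\mathbb B=\{y\perp\one_\pm:\|y\|_\infty\le c_1\}$. This zero depends smoothly on $W$, and
\begin{gather}
\|x(W)-y\|_\infty\lesssim\|F_W(y)\|_\infty\qquad(y\in\mathbb B),\label{eq:residual}\\
\|\partial^kx/\partial W_{ij}^k\|_1\lesssim_k n^{-1/2}\qquad(k\ge1).\label{eq:deriv}
\end{gather}
\end{lemma}

\begin{proof}
Put $L(M)=n^{-1}\big(D(\cH(M)\one)+\cH(M)\big)$. The Jacobian of $F_W$ is the symmetric matrix $F_W'(y)=L(X_W[y])$, and
\begin{equation}\label{eq:jac}
F_W'(0)=L(\Lambda_0)+\Xi+n^{-1/2}\cH(W).
\end{equation}
For $y\perp\one_\pm$ we have $\la y,L(\Lambda_0)y\ra=n^{-1}\sum(\Lambda_0)_{ij}(y_i+y_{m+j})^2\gtrsim\|y\|_2^2$. So for small $c_0$, the inverse of $F_W'(0)$ on $\one_\pm^\perp$ is bounded in $\ell^2$. The rows and columns of $X_W[0]$ have $\ell^2$ norm $O(\sqrt n)$, and the diagonal entries of $F_W'(0)$ are of order one. Hence $F_W'(0)y=f$ with $y\perp\one_\pm$ implies
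\[
|y_a|\lesssim|f_a|+n^{-1/2}\|y\|_2\lesssim\|f\|_\infty .
\]
Thus the inverse is also bounded in $\ell^\infty$.

The rows and columns of $X_W[0]$ have $\ell^1$ norm $O(n)$, so $\|F_W'(y)-F_W'(0)\|_{\infty\to\infty}\lesssim\|y\|_\infty$ for $\|y\|_\infty\le1$. For small $c_1$, the map $y\mapsto y-F_W'(0)^{-1}F_W(y)$ is therefore a $\frac12$-contraction on $\mathbb B$. It maps $\mathbb B$ into its interior when $c_0$ is small. This gives existence, uniqueness and \eqref{eq:residual}. Smoothness follows from the implicit function theorem.

The pseudoinverse of $F_W'(x)$ is bounded on $\ell^\infty$ and symmetric, so it is bounded on $\ell^1$. Differentiate $F_W(x(W))=0$ $k$ times in $W_{ij}$. This expresses $F_W'(x)\partial^kx$ as a sum of terms of two kinds. In terms of the first kind the explicit entry $W_{ij}$ is differentiated. These are supported on two coordinates, and by induction have size $O(n^{-1/2})$. Terms of the second kind equal $n^{-1}\cH(M)\one$ with
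\[
M_{ab}=X_W[x]_{ab}\prod_\mu\partial^{k_\mu}(x_a+x_{m+b}),\qquad 1\le k_\mu<k .
\]
Their $\ell^1$ norm is $O(\|\partial^{k_1}x\|_1)$. So \eqref{eq:deriv} follows by induction.
\end{proof}

We set $x(W)=0$ outside $\Omega$, and write $e^{x}=(u,v)\in\R^m\times\R^n$.

\begin{lemma}[Linearization]\label{lem:linear}
A noise matrix $W$ lies in $\Omega$ w.v.h.p., and $x_a(W)=-n\xi_a/d_a+O_\prec(n^{-1})$.
\end{lemma}

\begin{proof}
The first claim follows from the facts recalled with \eqref{eq:linear}. Put $y_a=-n\xi_a/d_a\prec n^{-1/2}$ and $V=\cH(W)$. Taylor expansion and \eqref{eq:jac} give
\[
F_W(y)=n^{-1}\cH(\Lambda_0)y+n^{-1/2}Vy+O_\prec(n^{-1})
\]
in $\ell^\infty$. The coordinates of the first term, and also $n^{-1}\la y,\one_\pm\ra$, are linear forms in $W$ with coefficients $O(n^{-3/2})$. By \eqref{eq:linear} they are $O_\prec(n^{-1})$.

For the second term, write $y_b=y_b^{(a)}+O(n^{-1/2}|V_{ab}|)$ for $b\ne a$, where $y^{(a)}_b$ is independent of the $a$th row of $V$. Then \eqref{eq:linear} gives $(Vy)_a\prec n^{-1/2}$. Now apply \eqref{eq:residual} to the projection of $y$ onto $\one_\pm^\perp$.
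\end{proof}

Suppose $X_W[0]$ is nonnegative and $W\in\Omega$. Then $X_W[0]$ is scalable. Its bipartite support graph is connected, since the kernel of $F_W'(0)$ is one-dimensional. So its potentials are unique up to translation along $\one_\pm$, and they equal $x(W)$.

\subsection{Proofs of the results on singular values}
Take $\Lambda_0=\Lambda^{\br,\bc}$, let $W$ be as in \eqref{eq:AW}, and put $\cD=D(e^x)$. Then w.v.h.p.
\begin{equation}\label{eq:congr}
\cH(A)=\cD\,\cH(W)\,\cD,\qquad n^{-1/2}\cH(X^{\br,\bc})=\cD\,\cH(W+n^{-1/2}\Lambda_0)\,\cD .
\end{equation}

\begin{lemma}[Sticking]\label{lem:stick}
Let $H=H_0+\cH(W)$ be regular, uniformly, at all points within a fixed distance of a bounded interval $J'$. Then $\lambda_k(\cD H\cD)-\lambda_k(H)\prec n^{-1}$ simultaneously for all $k$ with $\lambda_k(H)\in J'$. Moreover, unit eigenvectors of $\cD H\cD$ with eigenvalue in $J'$ have entries $O_\prec(n^{-1/2})$.
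\end{lemma}

\begin{proof}
By Lemma \ref{lem:linear}, $\Delta_w=w(I-\cD^{-2})$ is admissible for bounded $w$, and
\begin{equation}\label{eq:sylv}
\cD H\cD-w=\cD(H-w+\Delta_w)\cD .
\end{equation}
Let $\eta=n^{-1+\eps}$. By Corollary \ref{cor:stab}(c), w.v.h.p.\ $\Delta_E$ satisfies \eqref{eq:form} for all $E$ in a grid of mesh $\eta$ around $J'$. Then the form $H-E+\Delta_E$ is positive definite on the spectral subspace $\{H>E+\eta\}$ and negative definite on $\{H<E-\eta\}$. By \eqref{eq:sylv} and Sylvester's law of inertia,
\[
\lambda_k(H)>E+\eta\ \Rightarrow\ \lambda_k(\cD H\cD)>E,\qquad \lambda_k(H)<E-\eta\ \Rightarrow\ \lambda_k(\cD H\cD)<E .
\]
So the two eigenvalues differ by at most $2\eta$.

By \eqref{eq:sylv} and Corollary \ref{cor:stab}(a), the diagonal entries of $(\cD H\cD-E-\ii\eta)^{-1}$ are $O_\prec(1)$. A unit eigenvector $\psi$ with eigenvalue within $\eta$ of $E$ satisfies $|\psi_a|^2\le2\eta\im(\cD H\cD-E-\ii\eta)^{-1}_{aa}$, which proves the second claim.
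\end{proof}

To verify regularity we use the following known results. For matrices, $O_\prec$ in part (c) and in Lemma \ref{lem:iso} refers to $\la x,\cdot\,y\ra$ with deterministic unit vectors $x,y$.

\begin{prop}\label{prop:gram}
Let $G$ be the resolvent of $\cH(W)$ and $M=D(\fm)$. Let $J$ be as in Theorem \ref{thm:sticking}, and fix $\tau>0$. Let $w=E+\ii\eta$ with $E>0$, $\operatorname{dist}(E^2,J)\le\eps_*/2$ and $n^{-1+\tau}\le\eta\le c$, for a small constant $c$. Put $\Psi=(n\eta)^{-1/2}$.
\begin{description}
\item[(a)] \textup{(\cite[\S2]{AEK17}, \cite[\S2]{Alt17}.)} We have $\|M\|\lesssim1$ and $G_{aa}-\fm_a\prec\Psi$. The conclusion of Theorem \ref{thm:sticking}\textup{(ii)} holds for $WW^T$. Under \textup{(H)}, the functions $\fm_a$ are uniformly H\"older continuous away from $0$.
\item[(b)] \textup{(\cite[\S III]{DY22}.)} Both conclusions of Theorem \ref{thm:TW} hold with $W$ in place of $A$ and $\hat X^{\br,\bc}$ in place of $X^{\br,\bc}$.
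\item[(c)] \textup{(\cite[Thm.~1.5]{HKR18}.)} Let $\mathcal S(T)=\E[\cH(W)T\cH(W)]$, a deterministic linear map. If $G-M=O_\prec(\phi)$ with $1\le\phi\le n^{\tau/10}$, then $\Pi:=I+wG+\mathcal S(G)G=O_\prec(\phi^4\Psi)$.
\end{description}
\end{prop}

\begin{lemma}\label{lem:iso}
In the setting of Proposition \ref{prop:gram}, $G-M=O_\prec(\Psi)$. In particular, $\cH(W)$ is regular at $E$.
\end{lemma}

\begin{proof}
Put $T=G-M$, and suppose that $T=O_\prec(\phi)$ as in (c). By \eqref{eq:dyson}, $T=-M\Pi+M\mathcal S(T)G$. We have $\mathcal S(T)_{ab}=\delta_{ab}\sum_cS_{ac}T_{cc}+S_{ab}T_{ba}$. For unit vectors $x,y$, define the bounded deterministic vectors $x^b=(nS_{ab}\overline{\fm_a}\,x_a)_a$. Then
\[
\la x,M\mathcal S(T)Gy\ra=\frac1n\sum_bT_{bb}\la x^b,Gy\ra+\frac1n\sum_b\la e_b,T\overline{x^b}\ra\la e_b,Gy\ra\prec\phi^2\Psi,
\]
by (a) for the first sum and \eqref{eq:ward} for the second. So $T=O_\prec(\phi^4\Psi)=O_\prec(1)$.

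The bound $T=O(1)$ is trivial for $\eta\asymp1$. If $T=O_\prec(1)$ above some height $\eta$, then \eqref{eq:mono}--\eqref{eq:ward} give $T=O_\prec(n^{\tau/10})$ above $\eta n^{-\tau/10}$, and the previous paragraph improves this to $O_\prec(1)$. We reach $n^{-1+\tau}$ in boundedly many steps. One more application with $\phi=1$ finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:sticking}}]
Parts (i) and (iii) follow from \eqref{eq:congr} and Lemmas \ref{lem:stick} and \ref{lem:iso}. Part (ii) follows from Proposition \ref{prop:gram}(a) and part (i), applied to a slightly larger interval.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:TW}}]
The first claim follows from Theorem \ref{thm:sticking}(i) and Proposition \ref{prop:gram}(b). The second follows in the same way from Lemma \ref{lem:stick}, once we know that $\cH(W+n^{-1/2}\Lambda_0)$ is regular near $E_+=\sqrt{\lambda_+}$.

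Write $\cH(n^{-1/2}\Lambda_0)=\Theta\Sigma\Theta^*$, where $\Theta$ has $2k$ orthonormal columns and $\|\Sigma^{-1}\|=o(1)$. The resolvent in question is
\begin{equation}\label{eq:woodbury}
G-G\Theta(\Sigma^{-1}+\Theta^*G\Theta)^{-1}\Theta^*G .
\end{equation}
Each $\fm_a$ is the Stieltjes transform of a symmetric probability measure on $[-E_+,E_+]$. So $-\re\fm_a(E+\ii\eta)\ge E/(8E^2+2)$ for $E\ge E_+$ and $\eta\le1$. By H\"older continuity, $-\re\fm_a\gtrsim1$ for $E$ in a fixed neighborhood of $E_+$. There $\Theta^*M\Theta$ has a bounded inverse, and Lemma \ref{lem:iso} shows that \eqref{eq:woodbury} is $O_\prec(1)$.
\end{proof}

\subsection{Proofs of the spectral gap and the local circular law}
From now on $m=n$. Call a noise matrix \emph{standard} if all its variances equal $1/n$. Take $\Lambda_0=\theta\one\one^T$, put $\be=\one/\sqrt n$, and define
\[
B(W)=W+\theta\sqrt n\,\be\be^T,\qquad Q(W)=\big(D(u)D(v)\big)^{-1},\qquad T_z=B(W)-zQ(W).
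\]
With $Z=D(u)BD(v)$ we have
\begin{equation}\label{eq:pencil}
Z-z=D(u)\,T_z\,D(v).
\end{equation}
For $W=(X-\E X)/\sqrt{n\Var X_{11}}$, w.v.h.p.\ $Z=\theta\sqrt n\,Y$. For every $W\in\Omega$, we have $Z\be=Z^T\be=\theta\sqrt n\,\be$. With $P=I-\be\be^T$, the restriction of $Z$ to $\be^\perp$ is
\begin{equation}\label{eq:Zbar}
\bar Z=PD(u)WD(v)P+\theta n^{-1/2}P(u-\one)(v-\one)^TP .
\end{equation}
Let $U(z)=(|z|^2-1)/2$ for $|z|\le1$ and $U(z)=\log|z|$ otherwise. All estimates below are uniform for $z$ in a bounded set.

\begin{prop}[Local law for the Hermitization]\label{prop:circ}
Let $W$ be standard, fix $\eps>0$, and let $\eta\in[n^{-1+\eps},1]$. Let $y\ge\eta$ solve $y=\eta+y/(y^2+|z|^2)$, and put $M^z=(\cH(-zI)-\ii y)^{-1}$. Then $y$ and $\|M^z\|$ are bounded, and the following hold.
\begin{description}
\item[(a)] $\la x,[(\cH(W-z)-\ii\eta)^{-1}-M^z]x'\ra\prec(n\eta)^{-1/2}$ for deterministic unit vectors $x,x'$.
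\item[(b)] $\frac12\sum_k\log(s_k(W-z)^2+\eta^2)=nU(z)+O_\prec(n\eta)$.
\item[(c)] If $|z|\ge1+n^{-1/2+\eps}$, then $s_n(W-z)\ge n^{-3/4}$ w.v.h.p.
\end{description}
\end{prop}

These results are known, and do not require identically distributed entries. See \cite{AEK18,AK21} inside the unit disc, \cite[\S5]{AEK21} near the unit circle, and \cite{AEK18,EKS19} outside. Near the circle, the passage to all $\eta\ge n^{-1+\eps}$ is the monotonicity argument in \cite{CES21}. Part (b) is the averaged local law integrated in $\eta$. Part (c) reflects the gap of width $\asymp(|z|-1)^{3/2}$ in the spectrum of $\cH(W-z)$.

Define
\[
\ell(z)=\log|\det T_z|,\qquad\varphi_\eta(z)=\tfrac12\sum_k\log\big(s_k(T_z)^2+\eta^2\big)=\tfrac12\log|\det(\cH(T_z)-\ii\eta)| .
\]

\begin{lemma}\label{lem:pencil}
Let $W$ be standard. Then $\cH(B-z)$ and $\cH(T_z)$ are regular at $0$, and
\[
\sup_z|\varphi_\eta(z)-nU(z)|\prec1\qquad(n^{-2}\le\eta\le n^{-1}).
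\]
Regularity at $0$ also holds for $\cH(B(W)-zQ(W'))$, where $W'$ is obtained from $W$ by setting a deterministic set of entries in the first row to zero.
\end{lemma}

\begin{proof}
Use \eqref{eq:woodbury}, with the columns $(\be,0)$ and $(0,\be)$ for $\Theta$. Their span is invariant under $M^z$, and $\|(M^z)^{-1}\|\lesssim1$. So Proposition \ref{prop:circ}(a) shows that $\cH(B-z)$ is regular at $0$.

The matrix $\Delta=\cH(z(I-Q))$ is admissible by Lemma \ref{lem:linear}. It remains admissible for $W$ when $Q=Q(W')$, since $\xi(W)-\xi(W')$ is $O_\prec(n^{-1/2})$ in the first coordinate and $O_\prec(n^{-1})$ in the others. Corollary \ref{cor:stab}(c) gives the other regularity claims.

Let $\eta_1=n^{-1+\eps}$. By Corollary \ref{cor:stab}(b), replacing $T_z$ by $B-z$ changes $\varphi_{\eta_1}$ by $O_\prec(1)$. By interlacing, replacing $B-z$ by $W-z$ changes it by $O(\log n)$ w.v.h.p. So $\varphi_{\eta_1}=nU+O_\prec(n^\eps)$. By regularity,
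\[
0\le\varphi_{\eta_1}-\varphi_\eta\le\log\frac{\eta_1}\eta\sum_k\frac{\eta_1^2}{s_k(T_z)^2+\eta_1^2}\prec n^\eps .
\]
Since $\eps$ is arbitrary, the claim holds for each $z$. A grid argument gives the supremum.
\end{proof}

\begin{lemma}[No outliers]\label{lem:outliers}
If $W$ is standard, then w.v.h.p.\ $\bar Z$ has no eigenvalue of modulus at least $1+n^{-1/2+\eps}$.
\end{lemma}

\begin{proof}
By \eqref{eq:Zbar}, $\|\bar Z\|\lesssim1$ w.v.h.p. So it suffices to consider bounded $z$ with $|z|\ge1+n^{-1/2+\eps}$. Let $G$ be the resolvent of $\cH(W-z)$. By Proposition \ref{prop:circ}(c), (a) and \eqref{eq:ward}, deterministic unit vectors $x$ satisfy
\[
\|G(0)x\|^2\le2\|G(\ii n^{-3/4})x\|^2\prec n^{3/4}.
\]
For $\eta=n^{-7/8}$, the resolvent identity then gives $\la x,(G(0)-G(\ii\eta))x'\ra\prec n^{-1/8}$.

The lower left block of $G(0)$ is $R_z=(W-z)^{-1}$, and that of $M^z$ is $-\bar z(y^2+|z|^2)^{-1}I$. Hence $|\be^TR_z\be|\gtrsim1$ w.v.h.p., and
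\[
\|(B-z)^{-1}\|=\Big\|R_z-\frac{R_z\be\be^TR_z}{(\theta\sqrt n)^{-1}+\be^TR_z\be}\Big\|\prec n^{3/4}.
\]
So $H=\cH(B-z)$ satisfies $|H|\ge n^{-4/5}$ w.v.h.p. Apply \eqref{eq:form} with $E=0$, $\eta=n^{-7/8}$ and $\Delta=\cH(z(I-Q))$. It gives $\pm\Delta\le\frac34|H|$, and therefore $s_n(T_z)\ge n^{-4/5}/4$. A grid argument and \eqref{eq:pencil} finish the proof.
\end{proof}

We will twice replace the entries of a matrix one at a time, using the following facts. By \eqref{eq:deriv}, on $\Omega$,
\begin{equation}\label{eq:l1}
|\partial_{ij}B|_1=1,\qquad|\partial_{ij}^kQ|_1\lesssim_kn^{-1/2}\quad(k\ge1).
\end{equation}
Let $G$ be one of the resolvents from Lemma \ref{lem:pencil}, at $\ii n^{-1-\eps}$ with $\eps\le1/10$. Then $|G|_\infty\prec n^\eps$ by \eqref{eq:below}. By \eqref{eq:l1} and the resolvent identity, this bound holds uniformly when one entry of the argument of $B$ or of $Q$ ranges over $[-n^{-1/3},n^{-1/3}]$. We can therefore Taylor expand in that entry on an event of very high probability that depends only on the other entries. The functions we expand are bounded by $n^2$, so the complementary events are negligible.

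\begin{lemma}[Least singular value]\label{lem:lsv}
Let $W$ be standard with i.i.d.\ entries, and fix $\eps\in(0,1/100]$. Then
\[
\P\big(s_n(T_z)\le n^{-1-\eps}\big)\prec n^{-2\eps/3}.
\]
\end{lemma}

\begin{proof}
Put $\eta=n^{-1-\eps}$ and $G=(\cH(T_z)-\ii\eta)^{-1}$. The law of $T_z$ is invariant under simultaneous permutations of rows and columns. So the probability is at most
\begin{equation}\label{eq:wegner}
2\,\E\sum_k\frac{\eta^2}{s_k(T_z)^2+\eta^2}=2n\eta\,\E\im G_{11}.
\end{equation}

We first decouple the first row from $Q$. For $j=1,\dots,n$ in turn, replace $W_{1j}$ by an independent $g_j\sim N(0,1/n)$ in the argument of $B$, and by $0$ in the argument of $Q$. Lemma \ref{lem:pencil} covers all the intermediate matrices. At step $j$, let $f(a,a')$ be the value of $\im G_{11}$ when the entry is $a$ in $B$ and $a'$ in $Q$. By \eqref{eq:l1}, the derivatives of $f$ of order at most three are $O_\prec(n^{4\eps})$, and those involving $a'$ have an additional factor $n^{-1/2}$. The first two moments of $W_{1j}$ and $g_j$ agree. Taylor expansion at $(0,0)$ therefore gives
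\[
\E f(W_{1j},W_{1j})-\E f(g_j,0)\prec n^{-3/2+4\eps}.
\]
The $n$ steps change the right side of \eqref{eq:wegner} by $O_\prec(n^{-1/2+3\eps})$.

Let $T$ be the final matrix, and let $G$ now denote the resolvent of $\cH(T)$. Given $W$, only the first row of $T$ is random, and it equals $g^T$ plus a fixed vector. Choose a unit vector $\psi$, depending only on $W$, that is annihilated by the other rows, and put $\chi=(T\psi)_1$. One of $\re\psi$, $\im\psi$ has norm at least $1/\sqrt2$. Hence $\P(|\chi|\le\tau n^{-1/2})\lesssim\tau$ for all $\tau>0$.

Since $TT^*\ge T\psi\psi^*T^*=|\chi|^2e_1e_1^T$, we have
\[
\eta\im G_{11}=\eta^2\big[(TT^*+\eta^2)^{-1}\big]_{11}\le\eta^2/|\chi|^2 .
\]
Also $\eta\im G_{11}\prec n^{-1}$ by \eqref{eq:below}. Therefore $n\eta\,\E\im G_{11}\prec\tau+(n\eta/\tau)^2$. Take $\tau=(n\eta)^{2/3}$.
\end{proof}

From now on, $\varphi=\varphi_\eta$ with $\eta=n^{-1-2\eps}$, for a small fixed $\eps$. On the event $s_n(T_z)\ge n^{-1-\eps}$, regularity gives
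\[
0\le\varphi(z)-\ell(z)\le\sum_k\frac{\eta^2}{2s_k(T_z)^2}\le n^{-2\eps}\sum_k\frac{n^{-2}}{s_k(T_z)^2+n^{-2}}\prec n^{-2\eps}.
\]
So for i.i.d.\ entries and large $n$,
\begin{equation}\label{eq:pointwise}
\P\big(|\ell(z)-\varphi(z)|>n^{-\eps/2}\big)\le n^{-\eps/2}.
\end{equation}
The next lemma integrates this bound in $z$. It uses subharmonicity in place of a bound on extremely small singular values.

\begin{lemma}\label{lem:subh}
Let $W$ be standard, let $z_0$ be bounded, and let $n^{-1/2}\le r\lesssim1$. Let $\tilde\ell$ be a random subharmonic function on $\{|z-z_0|<3r\}$ with $\sup(\tilde\ell-nU)_+\prec1$. Suppose that for some $c>0$ and every $z$ in this disc, $\P(|\tilde\ell(z)-\varphi(z)|>n^{-c})\le n^{-c}$. Then, in probability,
\[
\frac1{nr^4}\int_{|z-z_0|\le r}|\tilde\ell-\varphi|\,d^2z\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
A nonpositive subharmonic function $g$ on $\{|z|<3\}$ satisfies $\|g\|_{L^2(|z|\le1)}\lesssim|g(0)|$. To see this, use the Riesz representation in $\{|z|<2\}$. For each location of the pole, the $L^2(|z|\le1)$ norms of the Poisson kernel and of the Green function are at most a constant times their values at $0$.

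Since $\nabla U$ is Lipschitz, $nU=h+O(nr^2)$ on our disc for an affine function $h$. Put $a=n^{c/8}nr^2$. With probability tending to one, $|\varphi-h|\le a$ and $\tilde\ell-h\le a$ on the disc, and $\tilde\ell(z_0)-h(z_0)\ge-2a$. Applying the previous paragraph to $\tilde\ell-h-a$ gives
\[
r^{-2}\int_{|z-z_0|\le r}|\tilde\ell-\varphi|^2\lesssim a^2 .
\]
By Markov's inequality, the set where $|\tilde\ell-\varphi|>n^{-c}$ has area at most $n^{-c/2}r^2$ with probability tending to one. Cauchy--Schwarz then gives $r^{-2}\int|\tilde\ell-\varphi|\lesssim n^{-c}+n^{-c/4}a=o(nr^2)$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:DS}(i)--(iii)}]
Part (i) is the case $k=1$ of Theorem \ref{thm:TW}. After normalizing the variances to $1/n$, $\nu$ is the Marchenko--Pastur law, with $\lambda_+=4$ and $\varpi=1/4$.

For (iii), put $f_r(z)=f((z-z_0)/r)$. The eigenvalue $\theta\sqrt n$ of $Z$ lies outside the support of $f_r$. By \eqref{eq:pencil}, w.v.h.p.\ we have Girko's formula
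\begin{equation}\label{eq:girko}
\sum_kf_r(\zeta_k)=\frac1{2\pi}\int(\nabla^2f_r)\,\ell\,d^2z .
\end{equation}
Since $\ell\le\varphi$, Lemma \ref{lem:pencil} and \eqref{eq:pointwise} show that Lemma \ref{lem:subh} applies to $\ell$. As $|\nabla^2f_r|\lesssim r^{-2}$, we can replace $\ell$ in \eqref{eq:girko} by $\varphi$, and then by $nU$, with an error that is $o(nr^2)$ in probability. Finally, $\nabla^2U=2\cdot1_{|z|\le1}$.

The upper bound in (ii) is Lemma \ref{lem:outliers}. The lower bound follows from (iii) with $z_0=1$ and $r=n^{-1/2+\eps}$.
\end{proof}

\subsection{Proof of bulk universality}
We first recall Osman's theorem. For a real $p\times p$ matrix $A_*$, write $\la\cdot\ra=p^{-1}\tr$ and
\[
H_z(\eta)=(|A_*-z|^2+\eta^2)^{-1},\quad\tilde H_z(\eta)=(|(A_*-z)^*|^2+\eta^2)^{-1},\quad G_z(\eta)=(\cH(A_*-z)-\ii\eta)^{-1}.
\]
The class $\mathcal X_p(\gamma,\omega)$ of \cite[Def.~2.1]{Osm24} consists of the matrices with $\|A_*\|\lesssim1$ such that
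\begin{equation}\label{eq:osm1}
\begin{gathered}
\eta\la H_z(\eta)\ra\asymp\eta^3\la H_z(\eta)^2\ra\asymp1,\qquad\eta^2\la H_z(\eta)H_{\bar z}(\eta)\ra\gtrsim\frac1{(\im z)^2+\eta},\\
\eta\eta'\la\tilde H_z(\eta)H_{z'}(\eta')\ra\gtrsim\frac{\eta\wedge\eta'}{|z-z'|^2+\eta\vee\eta'},
\end{gathered}
\end{equation}
and
\begin{equation}\label{eq:osm2}
|\la G_z(\eta)B_1G_{z'}(\eta')B_2\ra|\lesssim1,\qquad|\la G_z(\eta)E_-G_{\bar z}(\eta)E_-\ra|\lesssim\frac1{(\im z)^2+\eta}.
\end{equation}
Here $|z|^2,|z'|^2<1-\omega$ and $\eta,\eta'\in[p^{-\gamma},10]$, except that in the last bound of \eqref{eq:osm1}, $z'\in\C$ and $\eta'\in[p^{-\gamma},10\|A_*\|]$. Also $E_-=D(\one_p,-\one_p)$, and each $B_i$ is the identity, $\left(\begin{smallmatrix}0&I\\0&0\end{smallmatrix}\right)$, or the transpose of the latter. Given $t$ and $z_0$, define $\eta_0$ by $t\la H_{z_0}(\eta_0)\ra=1$. With all resolvents evaluated at $(z_0,\eta_0)$, set
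\[
\sigma(A_*)=\eta_0^2\la H\tilde H\ra+\frac{|\la H^2(A_*-z_0)\ra|^2}{\la H^2\ra}.
\]

\begin{prop}[Osman \cite{Osm24}]\label{prop:osman}
Fix a small $\gamma>0$ and $z_0$ with $\im z_0>0$ and $|z_0|^2<1-\omega$. Let $t\asymp p^{-\gamma/2}$.
\begin{description}
\item[(a)] Let $A_*\in\mathcal X_p(\gamma,\omega)$ be deterministic, and let $\Gamma$ have i.i.d.\ $N(0,1/p)$ entries. Then $\eta_0\asymp t$. The correlation functions of the eigenvalues of $\sqrt{p\sigma(A_*)}\,(A_*+\sqrt t\,\Gamma-z_0)$ converge to those of the Ginibre process, locally uniformly off a null set.
\item[(b)] Up to the implicit constants, the class is preserved by compression to a hyperplane.
\item[(c)] Let $A_*$ be a deterministic $1+o(1)$ multiple of a standard matrix with i.i.d.\ entries. With probability tending to one, $A_*\in\mathcal X_p(\gamma,\omega)$ and $\sigma(A_*)=1+o(1)$.
\end{description}
\end{prop}

Part (a) is \cite[Thm.~2.1]{Osm24}, part (b) is in \cite[\S3]{Osm24}, and part (c) is the input to the proof of \cite[Thm.~2.2]{Osm24}.

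\begin{lemma}\label{lem:class}
For small $\gamma$, the conclusion of Proposition \ref{prop:osman}\textup{(c)} persists if $A_*$ is compressed to a hyperplane and then perturbed by a real matrix of norm $O(p^{-1/5})$.
\end{lemma}

\begin{proof}
By part (b), the compression lies in the class. The perturbation multiplies the form $\|(A_*-z)y\|^2+\eta^2\|y\|^2$ by $1+O(p^{-1/5+\gamma})$, uniformly in $z\in\C$. The same then holds for $H_z$ and $\tilde H_z$ as forms, so \eqref{eq:osm1} is preserved. The traces in \eqref{eq:osm2} change by $O(p^{-1/5+3\gamma})$, so \eqref{eq:osm2} is preserved as well.

Compression changes each resolvent by a matrix of bounded rank. So under both operations, each trace in the definitions of $\eta_0$ and $\sigma$ changes by $O(p^{-1/5+C\gamma})$, where $C$ is an absolute constant. These traces are $O(p^{C\gamma})$-Lipschitz in $\eta$. Moreover, $-\partial_\eta\la H\ra=2\eta\la H^2\ra\gtrsim1$. Hence $\eta_0$ and $\sigma$ change by $O(p^{-1/5+C'\gamma})$ for an absolute constant $C'$.
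\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:DS}(iv)}]
By conjugation symmetry we may assume $\im z_0>0$. Fix a small $\gamma$, and put $t=n^{-\gamma/2}$ and $\eps=\gamma/100$. For a real $f\in C_c^\infty(\C)$, let
\[
f_n(z)=f(\sqrt n(z-z_0)),\qquad\mathcal L(W)=\frac1{2\pi}\int(\nabla^2f_n)\,\varphi\,d^2z .
\]
By \eqref{eq:girko} and Lemma \ref{lem:subh} with $r\asymp n^{-1/2}$, we have $\sum_kf_n(\zeta_k)-\mathcal L(W)\to0$ in probability. It suffices to show that $\mathcal L(W)$ converges in distribution to the corresponding linear statistic of the Ginibre process.

\smallskip\noindent\textbf{Step 1: Adding a Gaussian component.} Let $\Gamma$ have i.i.d.\ $N(0,1/n)$ entries. By \cite[Lem.~3.4]{EYY11}, there is a standard i.i.d.\ matrix $W_0$, independent of $\Gamma$, with the following property. The entries of
\[
W_t=\sqrt{1-t}\,W_0+\sqrt t\,\Gamma
\]
have the same first three moments as those of $W$, and their fourth moments differ by $O(tn^{-2})$.

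Replace the entries of $W$ by those of $W_t$ one at a time. All intermediate matrices are standard. We have $|\tr(GE_1\cdots GE_k)|\le|G|_\infty^k\prod|E_l|_1$, and $|G|_\infty\prec n^{2\eps}$ at height $n^{-1-2\eps}$. So \eqref{eq:l1} gives $\partial_{ij}^k\varphi\prec n^{2k\eps}$, uniformly in $z$. Since $\int|\nabla^2f_n|=O(1)$, the first five derivatives of $e^{\ii s\mathcal L}$ are $O_\prec(n^{10\eps})$ for fixed $s$. Taylor expansion to fourth order yields
\[
\E e^{\ii s\mathcal L(W)}-\E e^{\ii s\mathcal L(W_t)}\prec n^2\big(tn^{-2}+n^{-5/2}\big)n^{10\eps},
\]
which tends to zero. From now on, $x,u,v,T_z,\bar Z,\ell,\varphi$ refer to $W_t$.

\smallskip\noindent\textbf{Step 2: Decoupling it from the potentials.} The matrix $\Gamma^\circ=P\Gamma P$ has zero margins and is independent of the $\sigma$-field $\mathcal F$ generated by $W_0$ and $\Gamma-\Gamma^\circ$. The matrix $W_1=W_t-\sqrt t\,\Gamma^\circ$ is $\mathcal F$-measurable and satisfies $\xi(W_1)=\xi(W_t)$. So $W_1\in\Omega$ w.v.h.p. Put $x'=x(W_1)$ and $e^{x'}=(u',v')$. By \eqref{eq:residual}, $\|x'\|_\infty\prec n^{-1/2}$. Now
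\[
F_{W_t}(x')=\sqrt{t/n}\,\Big(D(u')\Gamma^\circ(v'-\one),\ D(v')\Gamma^{\circ T}(u'-\one)\Big).
\]
Given $\mathcal F$, the coordinates of $\Gamma^\circ(v'-\one)$ are centered Gaussians with variance at most $\|v'-\one\|_2^2/n\prec n^{-1}$, and likewise for the second component. By \eqref{eq:residual}, $\|x-x'\|_\infty\prec\sqrt t/n$.

Let $Z'$ be the operator on $\be^\perp$ given by \eqref{eq:Zbar} with $W_t,u',v'$ in place of $W,u,v$. Then
\begin{equation}\label{eq:close}
\|Z'-\bar Z\|\prec\sqrt t/n .
\end{equation}

\smallskip\noindent\textbf{Step 3: Passing to $Z'$.} Define the subharmonic function
\[
\tilde\ell(z)=\log|\det(Z'-z)|+\log|\theta\sqrt n-z|-\sum_ax_a .
\]
By \eqref{eq:pencil}, the same expression with $\bar Z$ in place of $Z'$ equals $\ell(z)$. The singular values of $\bar Z-z$ are among those of $Z-z$, which are w.v.h.p.\ within a factor $2$ of the singular values $s_k$ of $T_z$. By \eqref{eq:close}, Weyl's inequality and Lemma \ref{lem:pencil}, w.v.h.p.\ and uniformly in $z$,
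\[
\tilde\ell\le\sum_k\log(s_k+n^{-1})\le\varphi_{1/n}+\frac1n\sum_k(s_k^2+n^{-2})^{-1/2}=nU+O_\prec(1).
\]
On the event $s_n\ge n^{-1-\eps}$ we also have, w.v.h.p.,
\[
|\tilde\ell-\ell|\lesssim\|Z'-\bar Z\|\sum_ks_k^{-1}\prec\sqrt t\,n^\eps\le n^{-2\eps}.
\]
By Lemma \ref{lem:lsv} and \eqref{eq:pointwise}, Lemma \ref{lem:subh} applies to $\tilde\ell$. Hence $\mathcal L(W_t)$ differs by $o(1)$, in probability, from the sum of $f_n$ over the eigenvalues of $Z'$.

\smallskip\noindent\textbf{Step 4: The spectrum of $Z'$.} Put $C_1=PD(u')P$ and $C_2=PD(v')P$, viewed as operators on $\be^\perp$. Then $Z'=A_0+\sqrt t\,C_1\Gamma^\circ C_2$, where $A_0$ is $\mathcal F$-measurable and
\[
\|A_0-\sqrt{1-t}\,PW_0P\|\prec n^{-1/2}.
\]
Given $\mathcal F$, the matrix $C_1\Gamma^\circ C_2$ is a centered Gaussian with covariance $n^{-1}C_1^2\otimes C_2^2$, and $\|C_1^2\otimes C_2^2-I\|\prec n^{-1/2}$. So w.v.h.p.\ its conditional law is that of $(1-n^{-2/5})^{1/2}\Gamma_1+\Gamma_2$. Here $\Gamma_1$ has i.i.d.\ $N(0,1/n)$ entries in an orthonormal basis of $\be^\perp$, and $\Gamma_2$ is an independent centered Gaussian with covariance at most $2n^{-7/5}I$. A net argument gives $\|\Gamma_2\|\lesssim n^{-1/5}$ w.v.h.p.

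Thus, off an event of negligible probability, $Z'$ has the law of $A_*+\sqrt{t'}\,\Gamma'$. Here $t'\sim t$, the matrix $\Gamma'$ is real Ginibre of size $p=n-1$, and $A_*=A_0+\sqrt t\,\Gamma_2$ is independent of $\Gamma'$. By Lemma \ref{lem:class}, with probability tending to one, $A_*\in\mathcal X_p(\gamma,\omega)$ and $\sigma(A_*)=1+o(1)$. Apply Proposition \ref{prop:osman}(a) conditionally on $A_*$. The Ginibre process is determined by its correlation functions, so the eigenvalues of $\sqrt n(Z'-z_0)$ converge to it in distribution. With Steps 1 and 3, this completes the proof.
\end{proof}

\subsection{Proof of the equivalence of rescaling and conditioning}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:TV}}]
Let the entries of $X$ have mean one. By Sinkhorn's theorem there is a unique factorization $X=D(a)YD(b)$ with $Y\in\mathcal B_n$, $a,b>0$ and $\sum_jb_j=n$. We compare the joint law of $(Y,b/n)$ with $\mathrm{Unif}(\mathcal B_n)\otimes\mathrm{Dirichlet}(n,\dots,n)$. Put $\bar Y=Y-\be\be^T$. In this proof, $\Gamma$ is the Gamma function.

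\smallskip\noindent\textbf{Step 1: The likelihood ratio.} For the moment use the normalization $X_{ij}=e^{\alpha_i+\beta_j}Y_{ij}$ with $\beta_n=0$, and the coordinates $(Y_{ij})_{i,j<n}$ on $\mathcal B_n$. Then
\[
dX_{ij}=e^{\alpha_i+\beta_j}\big(dY_{ij}+Y_{ij}(d\alpha_i+d\beta_j)\big).
\]
Record the matrix in parentheses by its entries with $i,j<n$, its $n$ row sums, and its first $n-1$ column sums. This change of coordinates is unimodular. Since $dY$ has zero margins, the resulting linear map is block triangular. Its determinant is that of $\left(\begin{smallmatrix}I&Y\\Y^T&I\end{smallmatrix}\right)$ with the last row and column deleted. By the Schur complement formula, this is a principal $(n-1)$-minor of $I-Y^TY$. That symmetric matrix annihilates $\one$, so the minor equals $n^{-1}\det(I-\bar Y^T\bar Y)$.

The density of $(Y,\alpha,\beta)$ is therefore
\[
n^{-1}\det(I-\bar Y^T\bar Y)\,\exp\Big(n\sum_i\alpha_i+n\sum_j\beta_j-\sum_ie^{\alpha_i}(Ye^\beta)_i\Big).
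\]
Integrate out $\alpha$, and pass to $q=e^\beta/\sum_je^{\beta_j}=b/n$, for which $d\beta=dq/\prod_jq_j$. The density of $(Y,q)$ is
\[
n^{-1}\Gamma(n)^n\det(I-\bar Y^T\bar Y)\prod_jq_j^{n-1}\prod_i(Yq)_i^{-n}.
\]
Let $\mathcal V_n$ be the volume of $\mathcal B_n$ in our coordinates. The likelihood ratio with respect to the product law is
\begin{equation}\label{eq:LR}
\mathcal R=\frac{\mathcal V_n\,\Gamma(n)^{2n}\,n^{n^2-1}}{\Gamma(n^2)}\cdot\det(I-\bar Y^T\bar Y)\cdot\prod_i(Yb)_i^{-n}.
\end{equation}

\smallskip\noindent\textbf{Step 2: The three factors.} Canfield and McKay \cite{CM09} proved that
\[
\mathcal V_n=(2\pi)^{-n+1/2}\,n^{-n(n-1)}\exp\big(n^2+\tfrac13+O(n^{-1/2+\eps})\big).
\]
By Stirling's formula,
\[
\frac{\Gamma(n)^{2n}n^{n^2-1}}{\Gamma(n^2)}=(2\pi)^{n-1/2}\,n^{n(n-1)}\exp\big(-n^2+\tfrac16+O(n^{-2})\big).
\]
So the logarithm of the first factor in \eqref{eq:LR} is $\frac12+O(n^{-1/2+\eps})$.

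We evaluate the other two factors under the law of $X=\one\one^T+\sqrt n\,W$. By \eqref{eq:Zbar}, $\|\sqrt n\,\bar Y-PWP\|\prec n^{-1/2}$. Since $\|W\|_{\rm HS}^2=n+O_\prec(1)$, we get
\[
\log\det(I-\bar Y^T\bar Y)=-\|\bar Y\|_{\rm HS}^2+O_\prec(n^{-1})=-1+O_\prec(n^{-1/2}).
\]

The vector $b$ is proportional to $1/v$ and has mean one. Lemma \ref{lem:linear} and the bound $\be^TW\be\prec n^{-1/2}$ give $\|b-\one-W^T\be\|_2\prec n^{-1/2}$. The vector $y=Yb-\one=\bar Y(b-\one)$ has zero sum, and
\[
\|\sqrt n\,y-PWW^T\be\|_2\prec n^{-1/2}.
\]
The isotropic Marchenko--Pastur law \cite{BEKYY14} approximates $\be^T(WW^T-z)^{-1}\be$ by the Marchenko--Pastur Stieltjes transform, with error $O_\prec(n^{-1/2})$ at a fixed distance from $[0,4]$. By Cauchy's formula, $\be^T(WW^T)^k\be=k+O_\prec(n^{-1/2})$ for $k=1,2$. Hence
\[
n\|y\|_2^2=\be^T(WW^T)^2\be-(\be^TWW^T\be)^2+O_\prec(n^{-1/2})=1+O_\prec(n^{-1/2}).
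\]
The logarithm of the third factor is therefore, w.v.h.p.,
\[
-n\sum_i\log(1+y_i)=\tfrac n2\|y\|_2^2+O(n\|y\|_2^3)=\tfrac12+O_\prec(n^{-1/2}).
\]

\smallskip\noindent\textbf{Step 3: Conclusion.} The constants $\frac12$, $-1$ and $\frac12$ sum to zero, so $\log\mathcal R\prec n^{-1/2}$ under the law of $X$. The total variation distance between the two joint laws is $\E(1-\mathcal R^{-1})_+$, which is $O(n^{-1/2+\eps})$. Passing to the first marginal can only decrease it.
\end{proof}

\end{document}
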